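\documentclass[11pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\len}{\mathrm{Len}}
\newcommand{\loss}{\mathrm{loss}}
\newcommand{\Wass}{\mathrm{Wass}_\infty}

\newtheorem{proposition}{Proposition}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\title[The limit law of min-max matching]{The limit law of min-max optimal matching in two dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the min-max matching cost between $L^2$ independent uniform points and the Lebesgue measure on the flat torus of side $L$, centered and multiplied by $\ln^{1/4}L$, converges in law. The isoperimetric problem with a white-noise volume term has the same limit. This limit is neither Gaussian nor Gumbel: its right tail is $\exp(-x^{3/2+o(1)})$ and its left tail decays at least doubly exponentially. The proof follows an effective line tension through all scales of the dual problem and shows that, apart from this one number, the microscopic structure is forgotten.
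\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\subsection{Main result}
Let $\lambda$ be the Lebesgue measure on $\T_L:=(\R/L\mathbb{Z})^2$, where $N:=L^2$ is an integer, and let $\mu:=\sum_{i=1}^N\delta_{X_i}$ with independent uniform points $X_i$. The min-max matching cost $\Wass(\mu,\lambda)$ is the least $R$ for which some coupling of $\lambda$ and $\mu$ moves no mass farther than $R$.

Leighton and Shor \cite{LS} found that this cost is of order $\ln^{3/4}L$. Working on the square, Cheng, Otto, Palmieri and Wachtel \cite{COPW} proved that its expectation is asymptotic to $(\frac43a\ln L)^{3/4}$. The constant comes from a one-dimensional problem. For a planar white noise $\xi$ put
\begin{align*}
W(h):=\int dx\int_0^{h(x)}dy~\xi,\qquad D(h):=\frac12\int dx\,\big(\frac{dh}{dx}\big)^2,
\end{align*}
and let $nA_n$ be the maximum of $W-D$ over the continuous functions on $[0,n]$ which vanish at both ends and are affine between consecutive integers. Then, by \cite{OPW,OP},
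\begin{align}\label{a}
a:=\lim_{n\uparrow\infty}\frac{\E A_n}{\ln n}\in(0,\infty).
\end{align}

\medskip

We go from this law of large numbers to a limit theorem for the fluctuations.

\begin{theorem}\label{T:1}
There exist a real random variable $Z$ and deterministic numbers $m_L=(1+o(1))(\frac43a\ln L)^{3/4}$ such that, as $L\uparrow\infty$,
\begin{align*}
a^{-1}m_L^{1/3}\big(\Wass(\mu,\lambda)-m_L\big)\longrightarrow Z\quad\mbox{in law}.
\end{align*}
For some $c>0$ and as $x\uparrow\infty$,
\begin{align}\label{tails}
\PP(Z>x)=\exp(-x^{3/2+o(1)})\quad\mbox{and}\quad\PP(Z<-x)\le\exp(-ce^{2x}).
\end{align}
\end{theorem}

In particular, $Z$ is not constant, and the cost fluctuates on the scale $\ln^{-1/4}L$, which is below the distance between neighboring points. We have no formula for the law of $Z$, and we identify $m_L$ only to leading order. We work on the torus, since the limit should depend on the shape of the domain and we do not treat boundaries.

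\subsection{Heuristic derivation}
The proof makes the following three steps rigorous.

\medskip

\hspace{3mm}\emph{(i) From matchings to negative cycles.} Write $\Sigma^R$ for the closed $R$-neighborhood of $\Sigma$. By Strassen's theorem, $\Wass(\mu,\lambda)>R$ if and only if some set satisfies
\begin{align}\label{hall}
H_R(\Sigma):=\lambda(\Sigma^R\setminus\Sigma)-(\mu-\lambda)(\Sigma)<0.
\end{align}
Cut the boundary of such a set into long pieces. This gives a polygon whose edges have a random cost of about $R$ per unit length, and whose total cost is smaller than the enclosed noise. We call it a negative cycle.

\medskip

\hspace{3mm}\emph{(ii) The running tension.} Optimizing the curve on all scales below $r$ lowers the cost per length to an effective tension $\sigma(r)$. As found in \cite{COP}, $\frac{3}{4a}\sigma^{4/3}$ decreases by about one per unit of $\ln r$. Negative cycles appear at the length $L_c$ where the tension has dropped to order one. Increasing $R$ by $auR^{-1/3}$ multiplies $L_c$ by $e^u$, which explains the normalization in Theorem~\ref{T:1}.

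\medskip

\hspace{3mm}\emph{(iii) Loss of memory.} For a limit law, the probability of a negative cycle must depend only on $L/L_c$. The errors in (ii) do not obviously add up to a small quantity over $\ln L$ scales, and we never try to add them. We show instead that two microscopic models which have the same tension at some large scale have, at that scale, nearly the same edge costs as functions of the noise. To this end we compare the average of two optimal costs with the optimum of the averaged cost. The gap between them stays bounded. On the other hand, it grows by a fixed amount at every scale at which the two models have different optimizers. Hence they must agree at some scale, and from then on they stay close.

\subsection{Extension to the Gaussian isoperimetric problem}
Let $\xi_0$ be white noise on $\T_L$ minus its mean. A finite family $\gamma$ of closed oriented polygons with total homology class zero has a winding function $w_\gamma$. It is defined up to a constant and increases by one when an edge is crossed from left to right. Set
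\begin{align*}
I(\T_L):=\sup\Big\{\frac{\int w_\gamma\,\xi_0}{\len(\gamma)}~\Big|~\mbox{all edges of $\gamma$ have length $\ge1$}\Big\}.
\end{align*}

\begin{theorem}\label{T:2}
Theorem~\ref{T:1} holds for $I(\T_L)$ in place of $\Wass(\mu,\lambda)$, with the same $Z$ and with possibly different $m_L$.
\end{theorem}

\section{Motivation and context}

For the $p$-Wasserstein distance with $p<\infty$, the order of the cost is due to Ajtai, Koml\'os and Tusn\'ady \cite{AKT}. The leading constant was obtained in \cite{AST} for $p=2$ and in \cite{AGGT} for general $p$, and fluctuations of the quadratic cost on the torus are studied in \cite{FM}. For $p=\infty$, the closest earlier works are \cite{COPW} and \cite{COP}. The reduction in \cite{COPW} smooths the points on a scale $\gg\ln^{1/2}L$ and pays an error of that size, so it cannot see the fluctuations. Here the small scales are kept, as part of the cost of an edge.

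\medskip

Cheng, Otto and Palmieri \cite[Section 1.2]{COP} showed that the analogue of $I(\T_L)$ in a ball has standard deviation at most of order $\ln^{-1/4}L\,\ln\ln L$. They obtained an exponential bound on the right tail and a doubly exponential bound on the left tail. They left open whether these bounds are sharp, and noted that sharpness would suggest a Gumbel-type limit, as for the maximum of the Gaussian free field \cite{BDZ}. Theorem~\ref{T:2} settles the corresponding question on the torus. The scale $\ln^{-1/4}L$ is correct and a limit exists, but its right tail is lighter than exponential. Indeed, a loop of size $e^{-x}L_c$ still feels a tension of order $x^{3/4}$. It is negative with probability about $\exp(-x^{3/2})$, which the $e^{2x}$ possible positions cannot compensate.

\medskip

Several ideas of the proof are borrowed. The combination of shear invariance and Gaussian concentration comes from \cite{DEHP,DEP,OPW,OP}. The flatness of optimal curves and their geometric linearization follow \cite{RW,COP}. Setting a bounded total against a contribution from each scale is in the spirit of Aizenman and Wehr \cite{AW}. Forcing an optimizer through a favorable region goes back to van den Berg and Kesten \cite{BK}. It was done with Cameron--Martin shifts in the uniqueness proofs for the Liouville quantum gravity metric \cite{GM,DG}, which inspired Lemma~\ref{L:force}.

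\section{Proof}

We first state a limit theorem for a class of Gaussian models and prove it in Subsections~\ref{SS:apriori}--\ref{SS:T3}. Subsections~\ref{SS:gauss} and \ref{SS:dual} reduce the matching problem to this class. The quoted results (Q1)--(Q6) are stated in the appendix.

The constants $c,C>0$ are universal and may change from line to line. We write $A\lesssim B$ for $A\le CB$, and $A\sim B$ if also $B\lesssim A$. We use the norms
\begin{align*}
\|X\|_s:=\inf\{n>0\mid\E\exp((|X|/n)^s)\le e\}.
\end{align*}
A functional of the noise is \emph{$\omega$-Lipschitz} if adding $f\in L^2$ to $\xi$ changes it by at most $\omega\|f\|_{L^2}$. It is then within $\omega u$ of its median, except with probability $2e^{-u^2/2}$. We use a version of $\xi$ whose integral over a triangle is continuous in the vertices, and define all functionals pathwise. Suprema of the noise over polygons with boundedly many vertices are estimated by Dudley's bound and a union bound without further comment.

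\subsection{Edge models}\label{SS:models}
A \emph{chain} is an oriented polygonal path whose edges have lengths in $[1,3]$. For a polygonal path $\gamma$ in the plane, let $\chi_\gamma$ be the clockwise winding number of $\gamma$ closed by its chord, and put $W(\gamma):=\int\chi_\gamma\xi$.

Given $\sigma\gg1$, we always write
\begin{align*}
\tau:=\sigma^{4/3}.
\end{align*}
A \emph{model} with tension $\sigma$ and error $\kappa$, where $1\le\kappa\lesssim\tau^{9/10}$, assigns to each oriented segment $e$ with $1\le|e|\le3$ a cost $t(e)=T(|e|,\xi\circ\phi_e)$. Here $\phi_e$ is the rigid motion taking $[0,|e|]\times\{0\}$ to $e$. We require that $t$ be Borel and lower semicontinuous in $e$, and that
\begin{align}
&\mbox{$T(r,\cdot)$ is $100$-Lipschitz and depends only on the noise in $B_{10}$},\label{M1}\\
&\big\|\sup_{e\subset B_{10}}|t(e)-\sigma|e||\big\|_1\le\kappa\tau^{-1/4}.\label{M2}
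\end{align}

A \emph{cycle} in $\T_L$ is a finite family $\gamma$ of closed chains with total homology class zero. It is \emph{negative} if $\sum_{e\in\gamma}t(e)<\int w_\gamma\xi_0$, where $t$ is evaluated on the periodic extension of $\xi_0$. On a ball of radius $\le L/4$, the law of $\xi_0$ has density at most $2$ with respect to that of $\xi$, so local estimates carry over to the torus. We set
\begin{align*}
p(t,L)&:=\PP(\mbox{$t$ has no negative cycle in $\T_L$}),\\
t_u(e)&:=t(e)+au\tau^{-1/4}|e|,\\
U(t,L)&:=\inf\{u\mid\mbox{$t_u$ has no negative cycle in $\T_L$}\}.
\end{align*}

\begin{theorem}\label{T:3}
There exist a real random variable $Z$ satisfying \eqref{tails} and, for every model, a length $L(t)$ with $\ln L(t)=(\frac{3}{4a}+o(1))\tau$, such that the following holds. Along any sequence of models and tori with $\sigma\uparrow\infty$, $\tau^{1/2}\le\ln L\le\tau^{1.05}$ and $\ln(L/L(t))\to x\in[-\infty,\infty]$,
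\begin{align*}
U(t,L)\longrightarrow Z+x\quad\mbox{in law}.
\end{align*}
\end{theorem}

\subsection{The linear problem: a priori estimates}\label{SS:apriori}
Let $I$ be an interval with integer endpoints. For $p\in\R^2$, with $|p|$ the maximum norm, let $\ell_p$ be the affine function on $I$ with boundary values $p$, and put $S_I(p):=(W-D)(\ell_p)$. A \emph{skeleton} is a continuous function which is affine between consecutive integers. The shear $\xi^h(x,y):=\xi(x,y+h(x))$ preserves the law of $\xi$, and $W(h+g)-W(h)$ is $W(g)$ evaluated on $\xi^h$.

We need a class of perturbations of $W-D$ which is stable under coarse-graining and averaging. A \emph{scheme} is a countable set of configurations $\alpha$. Each of them comes with
\begin{itemize}
\item a width $|\alpha|$ and two piecewise affine paths $g_\alpha,g'_\alpha$ on $[0,1]$, bounded by $|\alpha|$;
\item a value $v_\alpha$, depending only on the noise in $[0,1]\times[-|\alpha|,|\alpha|]$, such that $v_\alpha-\frac12(W(g_\alpha)+W(g'_\alpha))$ is $\omega$-Lipschitz.
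\end{itemize}
We put $v_\alpha(p):=v_\alpha(\xi^{\ell_p})$ and $F(p):=\sup_\alpha v_\alpha(p)$, and require these functions to be continuous. They are stationary in $p$. Let $\loss_\alpha(p):=F(p)-v_\alpha(p)$. The scheme has \emph{constant} $\kappa\ge1$ if $\omega^2\le\kappa$ and
\begin{align*}
\big\|\sup_{|p|\le1}|F(p)-\E F(0)|\big\|_{3/2}\le\kappa,\qquad
\big\|\sup_{|p|\le1}\sup_\alpha(|\alpha|^2-\kappa\,\loss_\alpha(p))_+\big\|_{3/2}\le\kappa^3.
\end{align*}
It is \emph{simple} if $g_\alpha=g'_\alpha$ for all $\alpha$. A \emph{rule} is a scheme with a single configuration, whose paths vanish.

On an interval $I$ of length $M$, a configuration consists of a skeleton $h$ and one $\alpha_n$ for each unit step. Its value is $(W-D)(h)+\sum_nv_{\alpha_n}$, where $v_{\alpha_n}$ is evaluated on $\xi^h$ in the $n$-th strip. We write $F_n(h)$ for the supremum of the $n$-th term. The supremum of the values with boundary data $p$ is
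\begin{align*}
\cA_I(p)=S_I(p)+F_I(p),
\end{align*}
and the loss of a configuration, or of a skeleton, is its gap to this supremum. For the zero rule we write $\cA^0$, so that $\cA^0_{[0,n]}(0)=nA_n$.

Dividing lengths and values by $M$, we obtain the \emph{$M$-step scheme}. Its paths are $h-\ell_p+g_{\alpha_n}$ and $h-\ell_p+g'_{\alpha_n}$, its widths are $\|h-\ell_p\|_\infty+\max_n|\alpha_n|$, and $\omega$ is replaced by $\omega/\sqrt M$. By (i) below, optimal skeletons exist and $F_I$ is continuous. Restricting $h-\ell_p$ to rational values at the integers makes the set of configurations countable.

\begin{lemma}\label{L:apriori}
There is a universal integer $\kappa_0$ with the following property. Consider a scheme with constant $\kappa$, normalized by $\E F(0)=0$, and $I=[0,M]$ with $M\ge2$. There is $\Theta\ge1$, depending on the noise in $I\times\R$, with $\|\Theta\|_{3/2}\lesssim\ln^C(\kappa M)$ and such that for $|p|,|p'|\le M$:
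\begin{enumerate}
\item[(i)] every skeleton $h$ with boundary values $p$ satisfies
\begin{align*}
|W(h)-W(\ell_p)|+\sum_n|F_n(h)|\le\tfrac12D(h-\ell_p)+\kappa M\Theta;
\end{align*}
\item[(ii)] $|F_I(p)-F_I(p')|\le\kappa\Theta$ if $|p-p'|\le1/M$.
\end{enumerate}
Moreover,
\begin{enumerate}
\item[(iii)] if $M\ge\max\{\kappa,\kappa_0\}$, the $M$-step scheme has constant $\sqrt M$.
\end{enumerate}
\end{lemma}

{\sc Proof.} We allow $\Theta$ to grow by constant factors and assume $\Theta\ge\ln(\kappa M)$. Put $\Theta(q):=\Theta+C\ln(2+|q|/M)$. By a union bound over unit squares, we may choose $\Theta$ so that on every step, and for all boundary values $q\in\R^2$ of that step,
\begin{align}\label{env}
|F_n(q)|\le\kappa\Theta(q),\qquad|\alpha_n|^2\le\kappa\,\loss_{\alpha_n}(q)+\kappa^3\Theta(q),
\end{align}
and $W(\ell_q)$ oscillates by at most $\Theta(q)$ on the unit neighborhood of $q$.

Write $\mathsf D:=D(h-\ell_p)$, so that $\|h-\ell_p\|_\infty^2\le M\mathsf D$. By \eqref{env}, $\sum_n|F_n(h)|\le\mathsf D/4+C\kappa M\Theta$. Next, compress the vertical axis by a factor $2^j\sim1+(\mathsf D/M)^{1/2}$. The polygon formed by $h$ and $\ell_p$ then has edges of length $\ge1$ and total length $\lesssim M$, and it lies in $B_{CM}$. By (Q2) and a union bound over $j$,
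\begin{align*}
|W(h)-W(\ell_p)|\lesssim2^{j/2}M(I_*+\sqrt j)\quad\mbox{with}\quad\|I_*\|_2\lesssim\ln^{3/4}M.
\end{align*}
Young's inequality bounds the l.~h.~s.~by $\mathsf D/4+CM(1+I_*^{4/3})$, which gives (i). Since $D(h)=D(\ell_p)+\mathsf D$, comparison with $\ell_p$ yields
\begin{align}\label{coerc}
D(h-\ell_p)\le2\,\loss+4\kappa M\Theta.
\end{align}

For (ii), take an optimal skeleton for $p$ and move only its two endpoints. By \eqref{coerc} its slopes are $\lesssim(\kappa M\Theta)^{1/2}$, so $D$ changes by $\lesssim\kappa\Theta$. By \eqref{env} so do the other terms on the first and last step. Finally, $|S_I(p)-S_I(p')|\lesssim\Theta$.

For (iii), we use $\kappa\le M$. After rescaling, \eqref{env} and \eqref{coerc} give $|\alpha|^2\lesssim\loss+M\Theta$ for all configurations, and we have $\omega\le1$. It remains to bound the fluctuations of the rescaled $F$. For fixed $p$, the supremum over configurations of width $\le\varrho$ is $(\sqrt\varrho+1)$-Lipschitz. For $u\ge1$ and $\varrho^2=Mu^{2/3}\ln^CM$, it equals $F(p)$ except with probability $e^{-u}/4$. Hence $F(p)$ is within $M^{1/4}u^{2/3}\ln^CM$ of its median except with probability $Ce^{-u}$. A net of $CM^4$ points and (ii) now give
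\begin{align*}
\big\|\sup_{|p|\le1}|F(p)-\E F(0)|\big\|_{3/2}\le M^{1/4}\ln^CM\le\sqrt M
\end{align*}
for large $M$. \qed

\medskip

By (iii), the constant $\kappa_0^j$ improves to $\kappa_0^{\lceil j/2\rceil}$ after $\kappa_0^j$ steps. Iterating, we find that for a scheme with constant $\kappa$,
\begin{align}\label{fixed}
\mbox{the $l$-step scheme has constant $\kappa_0$ for all powers $l\ge(\kappa_0\kappa)^3$ of $\kappa_0$}.
\end{align}
If $\kappa=\kappa_0$, this holds for every power of $\kappa_0$.

The next lemma says that an optimal skeleton cannot collect much from a local random field. Let $\Delta h(n):=h(n+1)-2h(n)+h(n-1)$.

\begin{lemma}\label{L:entropy}
Let $h$ be an optimal skeleton on $[0,N]$ with zero boundary values, for a scheme with constant $2\kappa_0$. Let $X_n\ge0$ be a random function on $\R^2$ which depends only on the noise in $[n-2,n+1]\times\R$ and satisfies $\|\sup_QX_n\|_1\le1$ for all unit squares $Q$. Then, for some $\Gamma\ge0$ with $\E e^\Gamma\le2$,
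\begin{align*}
\sum_nX_n(h(n-1),h(n))+\sum_n|\Delta h(n)|^2\lesssim N+\Gamma.
\end{align*}
\end{lemma}

{\sc Proof.} An integer vector $\pi$ with $\pi_0=\pi_N=0$ is determined by its second differences, so $\sum_\pi\prod_n(1+|\Delta\pi(n)|)^{-2}\le C^N$. Let $X_n(\pi)$ be the supremum of $X_n$ over the skeletons with integer part $\pi$. By H\"older's inequality and the independence of disjoint strips, $\E\exp(c\sum_nX_n(\pi))\le C^N$. Summing over $\pi$ with the above weights, we get for all skeletons
\begin{align*}
\sum_nX_n(h(n-1),h(n))\lesssim N+\Gamma+\sum_n\ln(1+|\Delta h(n)|).
\end{align*}
By \eqref{coerc} with $M=2$, an optimal skeleton satisfies $|\Delta h(n)|^2\lesssim X'_n(h(n-1),h(n+1))$ for fields $X'_n$ of the same kind. We apply the same bound to $X'_n$ and absorb the logarithm into $|\Delta h(n)|^2$. \qed

\medskip

Consider two schemes with constant $2\kappa_0$. Using the optimal skeleton of each as a competitor for the other, Lemma~\ref{L:entropy} gives, for $\epsilon>0$ and $\bar c\in\R$,
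\begin{align}\label{stab}
\big\|\sup_{|p|\le1}|F-\tilde F-\bar c|\big\|_1\le\epsilon~\Longrightarrow~|(\cA-\tilde\cA)_{[0,N]}(0)-\bar cN|\lesssim\epsilon(N+\Gamma).
\end{align}

\subsection{The linear problem: loss of memory}
The goal of this subsection is to show that on large scales a rule only adds a constant per unit length.

\begin{proposition}\label{P:lin}
For every $\epsilon>0$ there is $l_\epsilon$ such that the following holds. For every rule with constant $\kappa$ and every power $l\ge l_\epsilon\kappa^3$ of $\kappa_0$, there is $\bar c\in\R$ with
\begin{align*}
\PP\big(|(\cA-\cA^0)_{[0,Nl]}(0)-\bar cNl|>\epsilon Nl\big)\le2e^{-N}\quad\mbox{for all }N\ge1.
\end{align*}
\end{proposition}

In the next two lemmas, $M$ is a large power of $\kappa_0$, and $\cA,\tilde\cA$ come from two simple schemes with constant $\kappa_0$ and $\omega\le1/M$. Their \emph{average} is the scheme whose configurations are the pairs $(\alpha,\tilde\alpha)$, with paths $g_\alpha,g_{\tilde\alpha}$, the larger of the two widths and the mean of the two values. It has constant $2\kappa_0$, and we write $\cG_I$ for its optimal value. The \emph{defect} is
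\begin{align*}
d(p):=\tfrac12(\cA+\tilde\cA)_{[0,M]}(p)-\cG_{[0,M]}(p)\ge0.
\end{align*}
We first show that a small defect makes $\cA-\tilde\cA$ nearly deterministic.

\begin{lemma}\label{L:var}
$\mathrm{Var}\,(\cA-\tilde\cA)_{[0,M]}(0)\lesssim M^{3/2}(\E d(0))^{1/2}+M\ln^CM$.
\end{lemma}

{\sc Proof.} Fix an integer $0<k<M$ and put
\begin{align*}
\Phi(\theta):=\max_y\big(\cA_{[0,k]}(0,y)+\cA_{[k,M]}(y,0)+\theta y\big).
\end{align*}
Let $s:=k(M-k)/M$. Shearing by the tent function of height $s\theta$ at $k$ shows that $\E\Phi(\theta)=\E\Phi(0)+s\theta^2/2$. If the losses of two skeletons $h,\bar h$ with zero boundary values add up to $\delta$, then for $\theta>0$
\begin{align*}
\theta|h(k)-\bar h(k)|\le\delta+\Phi(\theta)+\Phi(-\theta)-2\Phi(0).
\end{align*}
Taking expectations and optimizing in $\theta$, we get $\E|h(k)-\bar h(k)|\le(M\E\delta)^{1/2}$. An optimal skeleton $\bar h$ for $\cG$ has loss at most $2d(0)$ for both $\cA$ and $\tilde\cA$. So if $h,\tilde h$ are skeletons for $\cA,\tilde\cA$ whose expected losses tend to zero, then in the limit $\E\int|h-\tilde h|\lesssim M^{3/2}(\E d(0))^{1/2}$.

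Now approximate $\cA$ and $\tilde\cA$ by maxima over finitely many configurations. The gradient of such a maximum with respect to $\xi$ is the signed indicator of the region between the axis and the maximizing path, up to a vector of norm $\omega\sqrt M\le1$. The Gaussian Poincar\'e inequality therefore bounds the variance of the difference by a constant times
\begin{align*}
1+\E\int|h-\tilde h|+\E\sum_n(|\alpha_n|+|\tilde\alpha_n|).
\end{align*}
The expected losses tend to zero by dominated convergence, and the last term is $\lesssim M\ln^CM$ by \eqref{env} and \eqref{coerc}. \qed

\medskip

Conversely, a defect which occurs with positive probability is met by the optimizer with positive density. Let $d_i$ be the defect of the block $[iM,(i+1)M]$.

\begin{lemma}\label{L:force}
For $\delta>0$ and $M\ge M(\delta)$ there is $c_*=c_*(\delta,M)>0$ with the following property. Suppose that $\PP(d(0)\ge\delta M)\ge\delta$. Then for $N\ge M$, a measurably chosen optimal skeleton $h$ for $\cG_{[0,NM]}(0)$ satisfies
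\begin{align*}
\E\sum_id_i\big(h(iM),h((i+1)M)\big)\ge c_*NM.
\end{align*}
\end{lemma}

{\sc Proof.} We create a narrow attracting channel on each side of a block. Let $J$ be a large integer, and for $j\le J$ put $y_j:=jM^{1.01}$ and $p_j:=(y_j,y_j)$. Let $\Lambda:=M^{1.03}$, $K:=10\Lambda$ and $r:=M^{0.6}$. Define
\begin{align*}
V_j(x,y):=K\min\{1,(2-|y-y_j|/r)_+\}\quad\mbox{for }x\in[-1,0]\cup[M,M+1],
\end{align*}
and $V_j:=0$ for other $x$. Then $f_j:=\partial_yV_j$ satisfies $\|f_j\|_{L^2}\le M$. Let $\Omega$ be the event that (1) holds for some $j\le J$ and that (2)--(5) hold for all $j\le J$:
\begin{enumerate}
\item $d(p_j)\ge\delta M$.
\item $|d(p)-d(p_j)|\le\delta M/2$ for $|p-p_j|\le7r$.
\item For $|p|\le M^{1.01}$, the skeleton on $[-M,2M]$ with boundary values $p$, which equals $y_j$ on $[-1,M+1]$ and is affine on the two remaining intervals, has loss at most $\Lambda$ for $\cG$.
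\item On the steps $[-1,0]$ and $[M,M+1]$, all configurations of the average satisfy $|\alpha|^2\le2\kappa_0\loss_\alpha(p)+M+|p-p_j|$ for all $p\in\R^2$.
\item $|\int f_j\xi|\le M^2$.
\end{enumerate}
This event depends only on the noise in $[-M,2M]\times\R$. Its probability is as close to one as we like if $J$, and then $M$, is large. Indeed, by \eqref{fixed} the three $M$-step schemes have constant $\kappa_0$. So with probability tending to one, the $d(p_j)$ do not change if we allow only widths $\le M^{1.01}/3$, and after this restriction they are independent. Thus (1) fails with probability at most $(1-\delta)^J+o(1)$. For (2) we apply Lemma~\ref{L:apriori}(ii) to $m$ steps of the $(M/m)$-step schemes, where $m\sim M^{0.1}$ is a power of $\kappa_0$. It bounds the oscillation over distances $M/m^2\gg r$ by $M^{0.9}\ln^CM$. Item (3) follows from Lemma~\ref{L:apriori}(i), since the skeleton has Dirichlet energy $\lesssim J^2M^{1.02}$. Items (4) and (5) are tail bounds.

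\medskip

For $1\le i\le N-2$ and $q\in M\mathbb{Z}^2$, let $\ell_q$ be the line with values $q$ at the ends of the $i$-th block. We obtain $\Omega_{i,q}$ and $f_{i,q,j}$ by translating to this block and shearing along $\ell_q$. Let $E_{i,q,j}$ be the event that
\begin{itemize}
\item $q$ is obtained by rounding down the values of $h$ at the ends of the block;
\item $|h-\ell_q|\le M^{1.01}$ at $(i-1)M$ and at $(i+2)M$;
\item $\Omega_{i,q}$ holds, and $j$ is the first index in (1).
\end{itemize}
Apply Lemma~\ref{L:entropy} to the $M$-step scheme of the average, with $X_i$ equal to $c\ln(1/\PP(\Omega^c))$ times the indicator that $\Omega_{i,q}$ fails. If $\PP(\Omega^c)$ is small and $M$ is large, it gives
\begin{align}\label{count}
\sum_{i,q,j}\PP(E_{i,q,j})\ge N/2.
\end{align}

\medskip

Take $\xi\in E_{i,q,j}$ and add $f:=f_{i,q,j}$. We work in the sheared coordinates. Up to a constant common to all configurations, each of the two special steps gains the mean of $\int V_j$ over its two paths, with an error $\le\omega\|f\|_{L^2}\le1$. This mean lies in $[0,K]$.

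Modify $h$ as in (3). By (4), nearly optimal configurations on the two special steps have width $\le r$. So there is a configuration with old loss $\le\Lambda+1$ which gains at least $2K-2$. Consider now any optimal skeleton for $\xi+f$, completed to a configuration with new loss $\le1$. By comparison, its old loss is at most $\Lambda+6$, and on each special step the above mean is at least $K/2$. Hence on each special step one of its paths spends half of the time within distance $2r$ of $y_j$. The boundary values $p$ of that step therefore satisfy $|p-p_j|\le3(2r+|\alpha|)$, while (4) gives $|\alpha|^2\lesssim\Lambda+|p-p_j|$. It follows that $|p-p_j|\le7r$.

The shift does not change $d_i$. By (1) and (2), $\xi+f$ belongs to the event $E'_{i,q,j}$ that, at both ends of the block, $h$ is within $7r$ of $\ell_q+y_j$, and that $d_i\ge\delta M/2$ along $h$. By (5) and the Cameron--Martin formula,
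\begin{align*}
\PP(E'_{i,q,j})\ge e^{-2M^2}\PP(E_{i,q,j}).
\end{align*}
For fixed $i$ and $j$ the events $E'_{i,q,j}$ are disjoint. Together with \eqref{count}, this proves the claim with $c_*=\delta e^{-2M^2}/(4J)$. \qed

\medskip

{\sc Proof of Proposition~\ref{P:lin}.} Fix $\delta$ and $M\ge M(\delta)$. Let $l_0$ be the first power of $\kappa_0$ above $M^2(\kappa_0\kappa)^3$, and put $l_k:=M^kl_0$. By \eqref{fixed}, the last two lemmas apply to the $l_k$-step schemes of the given rule and of the zero rule. Fix an integer $k_*$ and the length $n:=l_{k_*+1}$. Let $\phi_k$ be the expected optimal value per unit length on $[0,n]$, with zero boundary values, for the average of the two $l_k$-step schemes. Then
\begin{align*}
\phi_0\le\phi_1\le\dots\le\phi_{k_*+1}=\tfrac1{2n}\E(\cA+\cA^0)_{[0,n]}(0).
\end{align*}
Applying \eqref{stab} to the average at scale $l_0$ and each of its two constituents gives $\phi_{k_*+1}-\phi_0\le C$, uniformly in $k_*$.

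If the hypothesis of Lemma~\ref{L:force} holds at scale $l_k$ with $k<k_*$, then $\phi_{k+1}-\phi_k\ge c_*$. This follows by using the optimal skeleton at scale $l_k$ as a competitor at scale $l_{k+1}$. Hence the hypothesis fails for some $k\le C/c_*+1$.

At that scale, \eqref{stab} gives $\|d(0)\|_1\lesssim M$, so that $\E d(0)\lesssim\sqrt\delta M$. Let $F,F^0$ belong to the two $l_{k+1}$-step schemes, and let $\bar c$ be the mean of $F-F^0$. By Lemma~\ref{L:var}, the variance of $(F-F^0)(p)$ is as small as we like if $\delta$ is small and $M$ is large. For every power $m$ of $\kappa_0$ with $\kappa_0\le m\le M$, Lemma~\ref{L:apriori}(ii) bounds the expected oscillation of $F-F^0$ over distances $m^{-2}$ by $Cm^{-1}\ln^Cm$. So $\sup_{|p|\le1}|F-F^0-\bar c|$ has arbitrarily small expectation. Since its norm $\|\cdot\|_{3/2}$ is at most $2\kappa_0$, its norm $\|\cdot\|_1$ is arbitrarily small as well. We conclude by \eqref{stab}, because $l_{k+1}$ divides $l$ if $l_\epsilon$ is large. \qed

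\subsection{Coarse-graining of edge models}
We return to a model $t$. The cost of a chain $\gamma$ in the plane is
\begin{align*}
\mathrm{cost}(\gamma):=\sum_{e\in\gamma}t(e)-W(\gamma).
\end{align*}
A path is \emph{flat} if its edges make angles $\le1/10$ with its chord. For a segment $e$ with $|e|\ge1$, let $t^*(e)$ be the least cost of a flat chain with chord $e$.

Consider a ball of radius $\le\tau^{200}$. Let $Y\in[1,\infty]$ be the least number such that all chains in the ball with a chord of length $r\ge1$ satisfy
\begin{align}\label{Y}
|\mathrm{cost}(\gamma)-\sigma\len(\gamma)|\le\tfrac12\sigma(\len(\gamma)-r)+Y\tau^{-1/4}r.
\end{align}
We call the ball \emph{good} if $Y\le\tau/\ln^3\tau$ and if the following holds. Whenever the endpoints of a segment $e$ in the ball with $|e|\ge\tau^{10}/2$ are moved by at most $10$, the noise in the swept quadrilateral is at most $\tau^{-4}|e|$ in absolute value.

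\begin{lemma}\label{L:flat}
\begin{enumerate}
\item[(i)] A ball is good except with probability $\exp(-\tau^{3/2}/\ln^7\tau)$. Moreover, $\PP(Y>\kappa u\ln^C\tau)\le e^{-u}$ for $1\le u\le\tau/(\kappa\ln^{C+3}\tau)$.
\item[(ii)] In a good ball, closed chains have positive cost. Every chain with a chord of length $r\ge1$ can be replaced, without increasing its cost, by a chain with the same chord, of length $\le(1+5Y/\tau)r$, whose edges make angles $\lesssim(Y/\tau)^{1/2}\ln\tau$ with the chord. This chain is flat.
\end{enumerate}
\end{lemma}

{\sc Proof.} Let $\gamma$ be a polygonal path with edges of length $\ge1$ and with $\len(\gamma)=(1+\delta)r$. If $\delta\le1$, its total variation transversally to the chord is $\lesssim\sqrt\delta\,r$. Choose a direction within angle $\tau^{-1/2}$ of the chord from a fixed net, and a dyadic $v\le1$ with $v\sim\sqrt\delta+\tau^{-1/2}$. Stretching transversally by $1/v$ leaves the length $\lesssim r$. So $|W(\gamma)|\lesssim I_*\sqrt v\,r$, where $I_*\ge1$ is a maximum of $\tau^C$ variables as in (Q2), for balls of radius $\tau^C$. If $\delta>1$, we use $|W(\gamma)|\le2I_*\len(\gamma)$. By Young's inequality, as long as $I_*\le c\sigma$,
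\begin{align}\label{W}
|W(\gamma)|\le\tfrac14\sigma(\len(\gamma)-r)+CI_*^{4/3}\tau^{-1/4}r,\qquad\|I_*\|_2\lesssim\ln\tau.
\end{align}
Let $Y_t:=\tau^{1/4}\sup|t(e)-\sigma|e||$, with the supremum over the ball. Then $Y\le C(Y_t+I_*^{4/3})$ whenever the r.~h.~s.~is at most $c\tau$. By \eqref{M2} we have $\|Y_t\|_1\lesssim\kappa\ln\tau$, and by \eqref{M1} the variable $Y_t$ is $100\tau^{1/4}$-Lipschitz. The condition on quadrilaterals fails with probability $\le e^{-c\tau^2}$. This proves (i).

For (ii), split a closed chain into one edge and the rest. Both parts have positive cost by \eqref{Y}. Next let $\theta:=5Y/\tau$. Suppose that a subchain has a chord of length $r'\ge1$ and is longer than $(1+\theta)r'$. By \eqref{Y}, replacing it by a straight chain lowers the cost. It also lowers the length by at least $\theta$, so after finitely many replacements no such subchain is left.

Then every subchain has a chord of length $\ge1$. Otherwise we could extend it, one edge at a time, until its chord first has length $\ge1$. This chord would have length at most $4$, and the subchain would be longer by at least $1$, a contradiction. Finally, if two nested subchains have comparable numbers of edges, projecting on the longer chord shows that the angle between their chords is $\lesssim\sqrt\theta$. Any edge is linked to the whole chain by $O(\ln\tau)$ such steps. \qed

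\medskip

We record four consequences, for segments in the inner half of a good ball. First, $t^*(e)$ is the least cost of any chain in the ball with chord $e$, and
\begin{align}\label{C1}
|t^*(e)-\sigma|e||\le Y\tau^{-1/4}|e|.
\end{align}
Second, for a polygonal path $\gamma$ with chord $e$ and edges $e_i$ of length $\ge1$,
\begin{align}\label{C2}
t^*(e)\le\sum_it^*(e_i)-W(\gamma).
\end{align}
For $10\le M\le|e|$, equality holds for some flat $\gamma$ with $|e_i|\in[M,3M]$, obtained by cutting an optimal chain at some of its vertices. Third, appending a few edges at both ends shows that for $|e|\ge\tau^{10}/2$,
\begin{align}\label{C3}
\mbox{moving the endpoints of $e$ by $\le10$ changes $t^*(e)$ by $\le\tau^{-3}|e|$}.
\end{align}
Fourth, if the ball is also good for $t_u$ and $u$ is bounded, the length bound in Lemma~\ref{L:flat}(ii) gives
\begin{align}\label{C4}
(t_u)^*(e)=t^*(e)+(u+o(1))a\tau^{-1/4}|e|.
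\end{align}

\begin{lemma}\label{L:global}
Let $\tau^{20}\le M\le\tau^{120}$ and $L\ge e^{10}M$. If $t^*$ has a negative cycle in $\T_L$ with edge lengths in $[M,3M]$, then $t$ has a negative cycle. The converse holds except with probability $L^2\exp(-\tau^{3/2}/\ln^7\tau)$.
\end{lemma}

{\sc Proof.} For the first claim, replace each edge by its optimal chain. For the converse, we may assume that all balls of radius $100M$ centered on a grid of mesh $\le M$ are good. Lift the components of a negative cycle to the plane. Those which are closed and have diameter $\le10M$ have positive cost, and we discard them.

Cut every other component at the successive first exits from balls of radius $M$. Then merge all pieces after the last cut point which is at distance $\ge M$ from the final point. The resulting pieces have chords of length in $[M,3M]$ and diameter $\le10M$. Each of them costs at least $t^*$ of its chord, so the chords form a negative cycle for $t^*$. \qed

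\medskip

The \emph{coarse-graining} of $t$ is obtained by restricting $t^*$ to $|e|\in[M,3M]$ with $M:=\tau^{20}$, and dividing lengths and costs by $M$.

\begin{lemma}\label{L:RG}
The coarse-graining is a model with error $\kappa^{1/4}\ln^C\tau$ and with a tension $\sigma'$ such that $|\sigma'-\sigma|\le\kappa\tau^{-1/4}\ln^C\tau$.
\end{lemma}

{\sc Proof.} Consider the chains with a chord of length $r$ and angles $\le\theta\le1/10$. They satisfy $\|\chi_\gamma\|_{L^2}\le r\sqrt\theta$, and the balls on which their edge costs depend have bounded overlap. So their least cost is $(r\sqrt\theta+C\sqrt r)$-Lipschitz. This gives \eqref{M1}, and lower semicontinuity follows by compactness.

Let $r_0:=\tau^{10}$, and let $\sigma'r_0$ be the median of $t^*(e)$ for $|e|=r_0$. The bound on $\sigma'-\sigma$ follows from \eqref{C1}. Let $Y'$ be the supremum of $\tau^{1/4}|t^*(e)-\sigma'|e||/M$ over $e\subset B_{10M}$ with $|e|\in[M,3M]$. We have to show that
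\begin{align}\label{Yprime}
\PP(Y'>\kappa^{1/4}u\ln^C\tau)\lesssim e^{-u}\quad\mbox{for }u\ge1.
\end{align}
It suffices to treat $u\le\tau/(\kappa\ln^C\tau)$. For larger $u$, \eqref{Yprime} then follows because $Y'$ is $C\tau^{1/4}$-Lipschitz.

By Lemma~\ref{L:flat}, except with probability $Ce^{-u}$, we may restrict to angles $\theta=(\kappa u/\tau)^{1/2}\ln^C\tau$ without changing $t^*$. We apply Gaussian concentration to the restricted minimum for a net of $\tau^C$ segments of length $r_0$, and use \eqref{C3}. Except with probability $Ce^{-u}$, we obtain
\begin{align*}
|t^*(e)-\sigma'|e||\le\kappa^{1/4}u\,\tau^{-1/4}|e|\ln^C\tau\quad\mbox{for all }e\subset B_{20M},~|e|\in[r_0,r_0+3].
\end{align*}
For a segment of length in $[M,3M]$, the upper bound in \eqref{Yprime} follows by subdividing it and using \eqref{C2}. For the lower bound, cut an optimal chain into pieces with chords of length in $[r_0,r_0+3]$ and a remainder, whose contribution $O(\sigma r_0)$ is negligible. Use the last display for the pieces, and \eqref{W} for the path formed by their chords. \qed

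\subsection{Geometric linearization}
Let $\beta:=10^{-3}$. We call a model \emph{regular} if $\kappa\le\tau^\beta$. An event holds \emph{with overwhelming probability} if, for every $k$, it fails with probability $\le\tau^{-k}$ once $\tau$ is large, uniformly over regular models.

Given a mesh $r_0$, we use in the frame of a segment $e$ the coordinates
\begin{align}\label{coord}
(x,y)=(r_0\hat x,r_0\tau^{-1/2}\hat y),
\end{align}
and we measure costs in units of $r_0\tau^{-1/4}$. In these units, $\xi$ is again a white noise. Let $l$ be the power of $\kappa_0$ in $[\tau,\kappa_0\tau)$, and let $n$ be the largest multiple of $l$ with $nr_0\le|e|$. We write $A(e)$ for $A_n$ evaluated in these coordinates. It does not depend on the model.

\begin{lemma}\label{L:normal}
Let $t$ be regular, $\epsilon>0$ and $\tau^{10}\le r_0\le\tau^{110}$. There is a constant $s_0$ such that for every $e$ with $\tau^2\le|e|/r_0\le\tau^5$, with overwhelming probability,
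\begin{align*}
\big|t^*(e)/|e|-s_0+\tau^{-1/4}A(e)\big|\le\epsilon\tau^{-1/4}.
\end{align*}
\end{lemma}

{\sc Proof.} Put $w:=\tau^{2\beta}$. With overwhelming probability the ball of radius $\tau^{200}$ is good, $Y\le w$, and there are optimal chains with angles $\le w\tau^{-1/2}$. We work on this event. If $e'$ is an initial part of $e$ with $s:=|e|-|e'|\in[10,|e|/10]$, then
\begin{align}\label{long}
|t^*(e)-t^*(e')-\sigma s|\lesssim w^2\tau^{-1/4}s.
\end{align}
The upper bound follows from \eqref{C1} and \eqref{C2}. For the lower bound, leave an optimal chain for $e$ at distance about $2s$ from its end, go straight to the end of $e'$, and then straight to the end of $e$. By \eqref{Y} this raises the cost by $\lesssim w^2\tau^{-1/4}s$. For $s<10$ we use \eqref{C3} in place of \eqref{long}.

\medskip

We now construct a rule. Put $X(e):=(\sigma|e|-t^*(e))\tau^{1/4}/r_0$. In the coordinates \eqref{coord}, let $e_p$ be the segment over $[0,1]$ with boundary values $p=(y,z)$. Let $X^\flat$ be defined as $X(e_0)$, but using only chains with angles $\le w\tau^{-1/2}$. Cover $[0,1]\times[-w,w]$ by a grid of mesh $\rho$, where $1/\rho=\lceil\tau^{10\beta}\rceil$ and the axis is a grid line. Define
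\begin{align*}
b:=\E\big[X^\flat\,\big|\,\mbox{integrals of the noise over the cells}\big].
\end{align*}
The chains in question are $Cw$-Lipschitz graphs, so $\chi_\gamma$ is constant on all but $Cw/\rho$ cells. The sum of their edge costs is $C\tau^{1/4}r_0^{-1/2}$-Lipschitz in our units. Hence $b$ is $C\sqrt w$-Lipschitz, and $X^\flat$ is $C\sqrt{w\rho}$-Lipschitz in the part of the noise orthogonal to the cells. With overwhelming probability, therefore, $|X(e_0)-b|\le\tau^{-3\beta}$. Moreover, $|\E b|\le w+1$. A net of mesh $1/\tau$ in $p$ shows that $b$ is a rule with constant $\tau^{3\beta}$.

We claim that, with overwhelming probability, for all $|p|\le\tau^{10}$,
\begin{align}\label{rule}
|X(e_p)-b(\xi^{\ell_p})|\le\left\{\begin{array}{ll}\tau^{-\beta}&\mbox{if }|z-y|\le\tau^{10\beta},\\
\tau^{3\beta}(1+|z-y|)&\mbox{otherwise.}\end{array}\right.
\end{align}
By \eqref{C3} and the modulus of continuity of the cell integrals, it is enough to consider a net of $\tau^C$ values of $p$, and hence a fixed $p$. The second bound follows from \eqref{C1} and the concentration of $b$.

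For the first bound, note that $|e_p|-r_0\le r_0\tau^{20\beta-1}$. By \eqref{long} we may replace $e_p$ by its initial part of length $r_0$. By rotation invariance, $X$ of this part is within $\tau^{-3\beta}$ of $b$ evaluated on the rotated noise. In the coordinates \eqref{coord}, the rigid motion and the shear differ by at most $\tau^{-0.9}$ on the grid. So the two vectors of normalized cell integrals, which have $O(w\rho^{-2})$ entries, differ by at most $\tau^{-1/4}$ in Euclidean norm, with overwhelming probability. Since $b$ is $C\sqrt w$-Lipschitz, \eqref{rule} follows.

\medskip

Let now $|e|=nr_0$. For a skeleton $h$ on $[0,n]$ with zero boundary values, slopes $v_j$ and edges $e_j$, put
\begin{align*}
\mathcal{E}(h):=W(h)-\tau\sum_j\Big(\sqrt{1+v_j^2/\tau}-1\Big)+\sum_jX(e_j).
\end{align*}
By \eqref{C2}, $X(e)\ge\mathcal{E}(h)$. Cut an optimal chain at the vertices closest to the lines $\hat x\in\mathbb{Z}$ and use \eqref{C3}. This gives a skeleton with $|v_j|\le2w$ and $X(e)\le\mathcal{E}(h)+n\tau^{-1}$. Expanding the square root and using \eqref{rule}, we obtain $X(e)\le\cA_{[0,n]}(0)+Cn\tau^{-\beta}$, where $\cA$ belongs to the rule $b$.

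Conversely, by \eqref{coerc} an optimal skeleton for $\cA$ has $\sum_jv_j^2\le n\tau^{4\beta}$ with overwhelming probability. Hence the steps falling under the second case of \eqref{rule} contribute an error $\lesssim n\tau^{-3\beta}$. Since $\tau(\sqrt{1+v^2/\tau}-1)\le v^2/2$, we get $X(e)\ge\cA_{[0,n]}(0)-Cn\tau^{-\beta}$.

Proposition~\ref{P:lin} now gives the claim for $|e|=nr_0$, with $s_0:=\sigma-\bar c\tau^{-1/4}$. For other lengths we use \eqref{long} with $s\le lr_0$. \qed

\medskip

The \emph{running tension} of a model is $\bar\sigma_t(r):=\E t^*(e)/r$, where $|e|=r$. Since $t^*(e)/|e|$ is $C$-Lipschitz, we may take expectations in estimates which hold with overwhelming probability.

\begin{lemma}\label{L:comp}
Let $t$ and $t'$ be regular models with the same tension.
\begin{enumerate}
\item[(i)] For bounded $v$ and $\tau^{15}\le r\le\tau^{105}$, uniformly,
\begin{align*}
\bar\sigma_t(e^vr)=\bar\sigma_t(r)-(av+o(1))\tau^{-1/4}.
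\end{align*}
\item[(ii)] Let $r,r'\in[\tau^{20},\tau^{100}]$ satisfy $\bar\sigma_t(r)\ge\bar\sigma_{t'}(r')+\epsilon\tau^{-1/4}$. If $\tau$ is large depending on $\epsilon$, then
\begin{align*}
p(t,xr\tau^{20})\ge p(t',xr'\tau^{20})-e^{-\tau}\quad\mbox{for }e^{10}\le x\le\exp(\tau^{1.2}).
\end{align*}
\end{enumerate}
\end{lemma}

{\sc Proof.} Let $\psi(x):=\E A_n$, where $n$ is the largest multiple of $l$ with $n\le x$. By Lemma~\ref{L:normal},
\begin{align*}
\bar\sigma_t(xr_0)=s_0-\tau^{-1/4}(\psi(x)+o(1))\quad\mbox{for }\tau^2\le x\le\tau^5.
\end{align*}
Let $v\in[1,2]$ and compare the meshes $r_0$ and $e^vr_0$. We find that $\psi(e^vx)-\psi(x)$ is independent of $x\in[\tau^2,\tau^4]$ up to $o(1)$. Summing along a geometric progression from $\tau^2$ to $\tau^4$ and using \eqref{a}, we identify its value as $av+o(1)$. Sums and differences give all bounded $v$, and (i) follows.

For (ii), rescale the two models so that $r$ and $r'$ become $1$, and let them depend on the same noise. With the mesh $\tau^{-3}$, the term $A(e)$ in Lemma~\ref{L:normal} is the same for both. Call a unit square bad if
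\begin{align*}
t^*(e)<t'^*(e)+\tfrac\epsilon2\tau^{-1/4}|e|
\end{align*}
for some $e$ starting in it with $|e|\in[1,3]$. By Lemma~\ref{L:normal} and \eqref{C3}, a square is bad with probability $\le\tau^{-100}$. These events have a finite range of dependence. Hence a ball of radius $100\tau^{20}$ contains more than $\tau^2$ bad squares with probability $\le e^{-c\tau^2}$.

Suppose that it contains fewer, and that it is good for both models. For $e$ in its inner half with $|e|\in[\tau^{20},3\tau^{20}]$, take a flat path with edge lengths in $[1,3]$ which gives equality in \eqref{C2} for $t$. At most $C\tau^2$ of its edges start in bad squares, and on each of them $|t^*-t'^*|\lesssim\sigma$ by \eqref{C1}. Using this path in \eqref{C2} for $t'$ gives $t'^*(e)\le t^*(e)$. By a union bound, this holds for all such $e$ in the torus, and Lemma~\ref{L:global} concludes. \qed

\subsection{Proof of Theorem~\ref{T:3}}\label{SS:T3}
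Let $t^{(0)}:=t$ and let $t^{(k+1)}$ be the coarse-graining of $t^{(k)}$. We write $\sigma_k,\tau_k,\kappa_k$ for the parameters of $t^{(k)}$ and $l_k:=\prod_{j<k}\tau_j^{20}$ for its unit of length. We continue as long as $\sigma_k$ exceeds a large constant. By Lemma~\ref{L:RG}, $\kappa_k\le\tau_k^{\beta/10}$ for $k\ge7$.

\medskip

\emph{The running tension.} The equality case of \eqref{C2} shows that the running tension of $t^{(k+1)}$ at length $r\le\tau_k^{100}$ equals that of $t^{(k)}$ at length $\tau_k^{20}r$, up to $O(\tau_k^{-10})$. Let $y_k$ be the running tension of $t^{(k)}$ at length $\tau_k^{70}$. By \eqref{C1}, $|y_k-\sigma_k|\le\kappa_k\tau_k^{-1/4}\ln^C\tau_k$. Lemma~\ref{L:comp}(i) gives, for $k\ge7$ and with $o(1)$ referring to $\tau_k\uparrow\infty$,
\begin{align}\label{flow}
\tfrac{3}{4a}\big(y_k^{4/3}-y_{k+1}^{4/3}\big)=(1+o(1))\ln(l_{k+1}/l_k).
\end{align}
Given a large $s\le\sigma/2$, put $T:=s^{4/3}$ and choose $k$ with $y_k\ge s>y_{k+1}$. Then $t^{(k)}$ is also a regular model with tension $s$. By Lemma~\ref{L:comp}(i), its running tension equals $s+o(T^{-1/4})$ at some length $r\in[T^{60},T^{95}]$. We define
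\begin{align*}
L(t,s):=l_k\,r\,T^{20}.
\end{align*}
Fix a large $s_*$. Summing \eqref{flow}, we find that $\ln(L(t,s)/l_j)\lesssim\tau_j$ for $j\le k$, that $\ln L(t,s_*)=(\frac{3}{4a}+o(1))\tau$, and that, uniformly in $t$,
\begin{align}\label{E1}
\ln\big(L(t,s_*)/L(t,s)\big)\sim T\quad\mbox{for }s\gg s_*.
\end{align}
Consequently, on a torus of side $L\le\exp(T^{1.1})L(t,s)$, the error probabilities in Lemma~\ref{L:global} add up, over all steps $j\le k$, to at most $\exp(-T^{3/2}/\ln^8T)$.

\medskip

\emph{Comparison of two models.} Let $\epsilon>0$, let $s$ be large depending on $\epsilon$, and let $t,t'$ be any two models with tensions $\ge2s$. We coarse-grain both down to tension $s$ and apply Lemma~\ref{L:comp}, with $e^{-\epsilon}r$ in place of $r$ for the first one. This gives
\begin{align}\label{E2}
p(t,e^{-\epsilon}xL(t,s))\ge p(t',xL(t',s))-\epsilon\quad\mbox{for }e^{11}\le x\le\exp(T^{1.1}).
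\end{align}

\medskip

\emph{Small and large tori.} For $s$ large depending on $\epsilon$, we claim that
\begin{align}
p(t,L)&\ge1-\exp(-T^{3/2}/\ln^9T)&&\mbox{if }\exp(\tau^{1/3})\le L\le e^{20}L(t,s),\label{E3}\\
p(t,L)&\le\epsilon&&\mbox{if }L\ge\exp(T^{1.06})L(t,s).\label{E4}
\end{align}
For \eqref{E3}, choose $j\le k$ and $M\in[\tau_j^{20},\tau_j^{120}]$ with $e^{10}\le L/(l_jM)\le e^{20}$. By Lemma~\ref{L:global} and \eqref{C1}, we are reduced to a torus of bounded size, with edges of length in $[1,3]$ and of cost $\ge\sigma_j|e|/2$. There we write $\int w_\gamma\xi_0=\sum_{e\in\gamma}\int\psi_e\xi_0$. Here $\psi_e$ is the mean-zero solution of $\Delta\psi_e=\mathrm{div}(\nu_e\mathcal{H}^1\llcorner e)$, and $\nu_e$ is the right-pointing normal. The map $e\mapsto\psi_e$ is bounded and H\"older continuous into $L^2$. So $\sup_e|\int\psi_e\xi_0|<\sigma_j/2$ except with probability $Ce^{-c\sigma_j^2}$, and then no cycle is negative.

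For \eqref{E4}, consider $t^{(k)}$ in a ball of radius $\exp(T^{1.05})$. With probability tending to one as $s\uparrow\infty$, all edges in it cost at most $2s|e|$, by Lemma~\ref{L:flat}(i). Moreover, by (Q2) it contains a closed chain with $W(\gamma)>2s\len(\gamma)$. A negative cycle for $t^{(k)}$ always gives one for $t$.

\medskip

\emph{A shift of the tension is a dilation.} Fix $u$ and $\epsilon$. By \eqref{C4} and Lemma~\ref{L:global}, used seven times, $p(t_u,L)$ lies between the values $p((t^{(7)})_{u\pm\epsilon/2},L/l_7)$ up to $o(1)$. By \eqref{C4} and Lemma~\ref{L:comp}(i), the running tension of $(t^{(7)})_u$ at length $r$ is that of $t^{(7)}$ at length $e^{-u}r$, up to $o(\tau^{-1/4})$. So Lemma~\ref{L:comp}(ii) gives, as $\sigma\uparrow\infty$ with $\tau^{1/2}\le\ln L\le\tau^{1.05}$,
\begin{align}\label{E5}
p(t,e^{\epsilon-u}L)-o(1)\le\PP(U(t,L)\le u)\le p(t,e^{-\epsilon-u}L)+o(1).
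\end{align}

\medskip

\emph{Convergence.} By \eqref{E1} and \eqref{E3}--\eqref{E5}, the variables $U(t,L(t,s_*))$ are tight along every sequence of models with $\sigma\uparrow\infty$. Consider two limit laws, coming from two such sequences. For each large $s$ we may pass to subsequences along which the l.~h.~s.~of \eqref{E1} converges. Then \eqref{E2}, used in both directions, and \eqref{E3}--\eqref{E5} show that the two laws are within L\'evy distance $C\epsilon$ of each other after a translation. As $\epsilon$ is arbitrary, they are translates of each other.

Let $Z$ have one of these laws. In view of \eqref{E5}, we can multiply $L(t,s_*)$ by a bounded factor to obtain $L(t)$ with $U(t,L(t))\to Z$. By \eqref{E5} again,
\begin{align}\label{E6}
p(t,e^{-x}L(t))\to\PP(Z\le x)
\end{align}
at continuity points, and $U(t,L)\to Z+x$ if $\ln(L/L(t))\to x\in\R$. The cases $x=\pm\infty$ follow from \eqref{E3}--\eqref{E5}.

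\medskip

\emph{Tails.} By \eqref{E1}, we have $e^{-x}L(t)\le L(t,s)$ for $T=cx$. So \eqref{E3} and \eqref{E6} give $\PP(Z>x)\le\exp(-x^{3/2}/\ln^Cx)$.

For $T=Cx$ we have instead $e^{-x}L(t)\ge e^{10}L(t,s)$. Consider, for the model $t^{(k)}$, the clockwise boundary of a square of side $100$. With probability $\ge1/2$ its cost is at most $Cs$. Add a large multiple of $s$ to the noise on the central unit square, and subtract it on a distant unit square. This does not change the edge costs and makes the cycle negative. By the Cameron--Martin formula, the cycle is negative with probability $\ge\exp(-Cs^2)$. Hence $\PP(Z>x)\ge\exp(-Cx^{3/2})$.

Finally take $s=s_*$. In the torus of side $L=e^xL(t)$, a ball of radius $L/4$ contains $ce^{2x}$ such squares at mutual distance $\ge100l_k$. Under white noise they are negative independently, each with probability $\ge c$. Thus $p(t,L)\le2\exp(-ce^{2x})$, and \eqref{E6} gives the left tail. \qed

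\subsection{Gaussian approximation}\label{SS:gauss}
We turn to the matching problem. In this and the next subsection, $R\sim\ln^{3/4}L$ and
\begin{align*}
\eta:=\mu-\lambda,\qquad l:=\ln^{1000}L,\qquad\varrho:=\ln^{3/5}L\ll R.
\end{align*}
An error $O(l^{0.99})$ on an edge of length $l$ is then $o(R^{-1/3}l)$. We say that an event holds \emph{with high probability} if its probability tends to one. Our goal is the following.

\begin{proposition}\label{P:match}
There exist a model $t$ with tension $R$ and a coupling of $\mu$ and $\xi_0$ such that for all fixed $u\in\R$ and $\epsilon>0$, with high probability,
\begin{align*}
U(t,L/l)<u-\epsilon~\Longrightarrow~\Wass(\mu,\lambda)\le R+auR^{-1/3}~\Longrightarrow~U(t,L/l)\le u+\epsilon.
\end{align*}
\end{proposition}

We use the coupling (Q3), with a grid of mesh $\sim l^{1/3}$.

\begin{lemma}\label{L:sample}
With high probability, the following hold.
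\begin{enumerate}
\item[(i)] For every ball of radius $l^{3/2}$ there is a measure $\pi(dy,dz)$, supported on $|y-z|\le\varrho$, whose marginals agree with $\lambda$ and $\mu$ on that ball.
\item[(ii)] Every null-homologous family $\gamma$ of closed polygons, with $n$ edges of length $\le4l$, satisfies $|\int w_\gamma(\eta-\xi_0)|\le nl^{0.7}$.
\end{enumerate}
\end{lemma}

{\sc Proof.} For (i), divide a square of side $\sim l^2$ dyadically into cells of side $\ln^{0.55}L$. By Bernstein's inequality, except with probability $L^{-10}$, all dyadic subsquares $Q$ of side $s$ satisfy $|\eta(Q)|\lesssim s\ln^{1/2}L$. Average $\mu$ over the cells and normalize the resulting density to have mean one. It is uniformly close to one.

Its martingale difference at scale $s$ is $O(s^{-1}\ln^{1/2}L)$ and has mean zero on the dyadic squares of side $2s$. By Poincar\'e's inequality, the integral of this difference over a set is $\lesssim\ln^{1/2}L$ times the relative perimeter of the set. There are $O(\ln\ln L)$ scales. So (Q4) transports the density to a constant with displacement $o(\varrho)$. A dilation, which moves points by $O(\ln^{1/2}L)$, corrects the normalization. A union bound over $L^2$ squares gives (i).

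For (ii), replace each edge by a path in the grid of length $\lesssim l$ and at distance $\lesssim l^{1/3}$. By (Q3) and the coarea formula, the resulting cycle contributes at most $Cnl^{2/3}\ln^2L$. Each edge leaves a signed region of area $\lesssim l^{4/3}$, on which $\eta$ and $\xi_0$ are both $O(l^{2/3}\ln L)$. For $\eta$, this follows from Bernstein's inequality for edges with endpoints in a grid of mesh $1/l$. It extends to all edges because strips of length $4l$ and width $C/l$ contain at most $\ln^2L$ points. \qed

\medskip

We next define the cost of a segment $e$ of integer length $r\in[l-1,3l]$. In its frame, let
\begin{align*}
\Pi:=\{y\le0\},\qquad\mathcal{O}:=\{|y|\le r,~-|y|\le x\le r+|y|\}.
\end{align*}
Cover $\mathcal{O}$ by $O(l^{0.2})$ cells of a grid of mesh $l^{0.9}$, for which the axis is a grid line. A \emph{local set} is a closed set $\Sigma$ which equals $\Pi$ outside $\mathcal{O}$, and whose boundary meets at most $l^{0.1}\ln L$ of these cells. We put $\chi_\Sigma:=1_\Sigma-1_\Pi$ and
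\begin{align*}
V_s(\Sigma):=\lambda\big((\Sigma^s\setminus\Sigma)\cap\mathcal{O}^{2R}\big),\qquad t^\eta(e):=\inf_\Sigma\Big(V_R(\Sigma)-\int\chi_\Sigma\,\eta\Big).
\end{align*}

\begin{lemma}\label{L:local}
Suppose that Lemma~\ref{L:sample}(i) holds. Then $|t^\eta(e)-Rr|\lesssim\varrho r$, and local sets within $1$ of the infimum satisfy
\begin{align}\label{tight}
V_{R-1}(\Sigma)-V_\varrho(\Sigma)\le(1+o(1))Rr.
\end{align}
For any local sets satisfying \eqref{tight} and for $|R'-R|\le1$,
\begin{align}\label{deriv}
V_{R'}(\Sigma)-V_R(\Sigma)=(1+o(1))(R'-R)r.
\end{align}
\end{lemma}

{\sc Proof.} Along each vertical line through $e$, the distance to $\Sigma$ is $1$-Lipschitz and goes from $0$ to $\infty$. Hence $\partial_sV_s\ge r$ for $s<2R$. With the local plan $\pi$,
\begin{align*}
\int\chi_\Sigma\,\eta=\int(\chi_\Sigma(z)-\chi_\Sigma(y))\,d\pi\le V_\varrho(\Sigma)+C\varrho r.
\end{align*}
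Since $\Pi$ has cost $Rr+O(R^2)$, the first two claims follow.

Fix $\delta>0$. By \eqref{tight} and $\partial_sV_s\ge r$, there is $s\in[(1-2\delta)R,(1-\delta)R]$ with $\partial_sV_s\le(1+o(1))r$. Apply (Q6) to the intersection of $\Sigma$ with a square of side $20r$ centered at the origin. Outside $\mathcal{O}^{2R}$, the derivative of its parallel area is $O(r)$ and varies with $s$ only by $O(R)$. So $\partial_sV_s\le(1+C\delta)r$ on $[R-1,R+1]$, which gives \eqref{deriv}. \qed

\medskip

Let $G_r(n)$ be the expectation of $t^\eta(e)$ when each cell $Q$ contains $n_Q$ independent uniform points. Adding a point changes $t^\eta(e)$ by at most one. So $G_r$ is $1$-Lipschitz for the $\ell^1$-norm, and we extend it to real vectors with the same constant. For $|e|\in[l,3l]$ we define
\begin{align*}
t(e):=G_{\lfloor|e|\rfloor}\Big(\big(\lambda(Q)+\int_Q\xi\big)_Q\Big),
\end{align*}
with the cells taken in the frame of $e$. At integer lengths we take the smaller of the two one-sided values. After dividing lengths and costs by $l$, this function satisfies \eqref{M1}. Until the end of Subsection~\ref{SS:dual} we keep the original units.

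Fix a set of at most $L^3$ segments such that every $e$ has an approximation $\bar e$ in this set, with the integer length used for $t(e)$ and with endpoints within distance $2$ of those of $e$.

\begin{lemma}\label{L:surrogate}
With high probability, $|t(e)-t^\eta(\bar e)|\le l^{0.97}$ for all $e$, where $t$ is evaluated on $\xi_0$. The rescaled $t$ is a model with tension $R$.
\end{lemma}

{\sc Proof.} Condition on the numbers of points in the cells of $\bar e$. With high probability these are at most $2l^{1.8}$, for all $\bar e$. For each local set, the value then depends on the positions of at most $2l^{1.9}\ln L$ points. By (Q5), $t^\eta(\bar e)$ is within $l^{0.96}$ of $G_{|\bar e|}((\mu(Q))_Q)$ except with probability $L^{-10}$.

By Lemma~\ref{L:sample}(ii), replacing $\mu(Q)$ by $\lambda(Q)+\int_Q\xi_0$ changes $G_{|\bar e|}$ by $O(l^{0.9})$. Passing from the cells of $\bar e$ to those of $e$ changes each integral of $\xi_0$ by $O(l^{0.45}\ln L)$. This proves the first claim.

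Together with Lemma~\ref{L:local}, it shows that the supremum in \eqref{M2} is $O(\varrho)$ with high probability. The same is true for $\xi$ in place of $\xi_0$, since their laws on $B_{20l}$ are close in total variation. Gaussian concentration gives \eqref{M2} with $\kappa\lesssim\varrho\tau^{1/4}\sim\tau^{0.85}$. \qed

\subsection{The dual problem}\label{SS:dual}
Let $R':=R+auR^{-1/3}$. To prove Proposition~\ref{P:match}, we need to know that a minimizer of $H_{R'}$ in \eqref{hall} has a regular boundary on scales $\gg R$. A minimizer exists, since $H_{R'}(\Sigma)=\lambda(\Sigma^{R'})-\mu(\Sigma)$ and it suffices to consider subsets of the sample. We replace it by the largest set $\Sigma$ with the same neighborhood $\Sigma^{R'}$, which is still a minimizer, and put
\begin{align*}
\mathfrak{m}:=R^{-1}\lambda\llcorner(\Sigma^{R'}\setminus\Sigma^\varrho),\qquad\rho:=\ln^2L.
\end{align*}

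\begin{lemma}\label{L:reg}
Suppose that Lemma~\ref{L:sample}(i) holds, and let $x\in\partial\Sigma$. Then $\mathfrak{m}(B_s(x))\sim s$ for $R\le s\le l^{5/4}$. Along any sequence with $L\uparrow\infty$ and $\rho\le s\le l$, a subsequence of the sets $(\Sigma-x)/s$ converges to a half-plane. The sets converge in $L^1_{loc}$, their boundaries converge locally in Hausdorff distance, and the rescaled measures $\mathfrak{m}$ converge to the length measure on the boundary line.
\end{lemma}

The proof is given in the appendix.

\medskip

{\sc Proof of Proposition~\ref{P:match}.} We work on the events of Lemmas~\ref{L:sample} and \ref{L:surrogate}. By Lemma~\ref{L:sample}(ii), we may also assume that $\eta$ is $O(l^{0.7})$ on the quadrilateral between any $e$ and $\bar e$.

\medskip

Suppose first that there is a coupling $\pi(dy,dz)$ of $\lambda$ and $\mu$ with $|y-z|\le R'$. Let $\mathrm{cr}_e(y,z)$ be the signed number of crossings of $e$ by the segment from $y$ to $z$, and put $\Phi(e):=\int\mathrm{cr}_e\,d\pi$. For every cycle $\gamma$,
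\begin{align*}
\int w_\gamma\,\eta=\int(w_\gamma(z)-w_\gamma(y))\,d\pi=\sum_{e\in\gamma}\Phi(e).
\end{align*}
Applied to the quadrilateral, this identity gives $\Phi(e)=\Phi(\bar e)+O(l^{0.7})$.

Let $\Sigma$ be a nearly optimal local set for $\bar e$, and consider $\mathrm{cr}_{\bar e}(y,z)+\chi_\Sigma(z)-\chi_\Sigma(y)$. This expression is bounded, and it vanishes for $y\notin\mathcal{O}^{2R}$. For all other $y$ at distance $\ge10R$ from the ends of $\bar e$, it equals $1_\Sigma(z)-1_\Sigma(y)$, which is at most $1_{\Sigma^{R'}\setminus\Sigma}(y)$. Integrating against $\pi$, we get
\begin{align*}
\Phi(\bar e)\le V_{R'}(\Sigma)-\int\chi_\Sigma\,\eta+CR^2.
\end{align*}
By \eqref{deriv} and Lemma~\ref{L:surrogate}, $\Phi(e)\le t(e)+(u+o(1))aR^{-1/3}|e|$. In view of Lemma~\ref{L:sample}(ii), $t_{u+\epsilon}$ has no negative cycle. This is the second implication.

\medskip

Suppose now that $\Wass(\mu,\lambda)>R'$, and let $\Sigma$ be the minimizer above. Since $H_{R'}(\Sigma)<0$, it is neither empty nor the whole torus. By Lemma~\ref{L:reg}, in every ball of radius $100l$ centered on $\partial\Sigma$, the boundary is within $o(l)$ of a line, with $\Sigma$ on one side of it. Following the boundary, with $\Sigma$ to the right, we obtain disjoint closed polygons with edge lengths in $[1.7l,2.3l]$. They bound a set which differs from $\Sigma$ only within distance $o(l)$ of the polygons.

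We adjust each vertex so that $\partial\Sigma$ can be cut there at small cost. Consider the strips of width $\rho$ which are perpendicular to the local line and within distance $l/10$ of the vertex. We intersect them with the ball of radius $10l$. By Lemma~\ref{L:reg} at scale $l$, one of them has $\mathfrak{m}$-measure $\le(1+o(1))\rho$. We call its central line the \emph{cut}, and take a point $x_i\in\partial\Sigma$ on it as the new vertex. By Lemma~\ref{L:reg} at scale $\rho$, the ball $B_{\rho/2}(x_i)$ already has measure $(1+o(1))\rho$. The lower bound on $\mathfrak{m}$ then shows that, within distance $\rho/4$ of the cut, $\partial\Sigma$ is confined to $B_\rho(x_i)$.

Let $\gamma$ be the cycle with vertices $x_i$ and edges $e_i$. Consider the region between the two cuts at the ends of $e_i$, within distance $l/2$ of $e_i$ and outside the balls of radius $2\rho$ around its ends. Let $\Sigma_i$ be the closure of the set which equals $\Sigma$ in this region and the half-plane of $\bar e_i$ elsewhere. The region lies in the domain $\mathcal{O}$ of $\bar e_i$, because the cuts are nearly perpendicular to $e_i$. By Lemma~\ref{L:reg}, $\partial\Sigma_i$ meets $O(l^{0.1})$ cells and \eqref{tight} holds. In particular, $\Sigma_i$ is a local set.

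The regions are disjoint, and $\Sigma$ agrees with the half-plane along their boundaries, except near the vertices. So for $n$ edges,
\begin{align*}
\sum_iV_{R'}(\Sigma_i)\le\lambda(\Sigma^{R'}\setminus\Sigma)+Cn\rho^2.
\end{align*}
Moreover, $1_\Sigma$ equals $w_\gamma+\sum_i\chi_{\Sigma_i}$, up to the quadrilaterals between $e_i$ and $\bar e_i$ and up to bounded functions on the balls $B_{C\rho}(x_i)$. By Lemma~\ref{L:sample}(i), each of these balls contains $O(\rho^2)$ points. Therefore, by \eqref{deriv},
\begin{align*}
0>H_{R'}(\Sigma)\ge\sum_i\big(t^\eta(\bar e_i)+(u-o(1))aR^{-1/3}|e_i|\big)-\int w_\gamma\,\eta.
\end{align*}
By Lemmas~\ref{L:sample}(ii) and \ref{L:surrogate}, $\gamma$ is a negative cycle for $t_{u-\epsilon}$. This is the first implication. \qed

\subsection{Proof of Theorems~\ref{T:1} and \ref{T:2}}
We combine Proposition~\ref{P:match} with Theorem~\ref{T:3}, applied to the torus of side $L/l$. For $R=(1\pm\delta)(\frac43a\ln L)^{3/4}$, we are in the case $x=\mp\infty$. So a median $R_L$ of $\Wass(\mu,\lambda)$ satisfies $R_L=(1+o(1))(\frac43a\ln L)^{3/4}$.

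Now take $R=R_L$, and put $x_L:=\ln(L/(lL(t)))$ for the corresponding model. If $x_L\to\pm\infty$ along a subsequence, then $\Wass(\mu,\lambda)$ would lie strictly on one side of its median with high probability. Hence $x_L$ is bounded, and
\begin{align*}
a^{-1}R_L^{1/3}\big(\Wass(\mu,\lambda)-R_L\big)-x_L\longrightarrow Z\quad\mbox{in law}.
\end{align*}
This is Theorem~\ref{T:1} with $m_L:=R_L+ax_LR_L^{-1/3}$.

For Theorem~\ref{T:2}, take the model $t(e):=\sigma|e|$. Every edge of length $\ge1$ can be subdivided into a chain, so $U(t,L)=a^{-1}\sigma^{1/3}(I(\T_L)-\sigma)$. The same argument applies. \qed

\section{Appendix}

We use the following results from the literature.

\begin{enumerate}
\item[(Q1)] The limit \eqref{a} exists. For dyadic $n$, \cite[Theorem 1]{OP} gives $\E A_n=a\ln n+O(1)$. This extends to all integers by binary expansion, since $n\E A_n$ is superadditive.
\item[(Q2)] \cite[Theorem 1 and Section 1.2]{COP}. Let $I_r$ be the maximum of $W(\gamma)/\len(\gamma)$ over closed polygons in $B_r$ with edges of length $\ge1$. Then $\E I_r/\ln^{3/4}r$ has a positive finite limit, and $\|I_r-\E I_r\|_2\lesssim1$.
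\item[(Q3)] \cite[Lemma 5]{COPW}. Let $L/l\in\mathbb{N}$. There is a coupling of $\mu$ and $\xi_0$ such that the maximum of $|(\mu-\lambda-\xi_0)(\Sigma)|/P(\Sigma)$, over unions $\Sigma$ of squares of the grid of mesh $l$, has norm $\|\cdot\|_1\lesssim l^{-1}\ln L$. Here $P$ is the perimeter relative to $(0,L)^2$, which is at most the perimeter in $\T_L$.
\item[(Q4)] \cite[Proposition 1]{COPW}. Let $f$ be a density of mean one on a square, with $\|f-1\|_{L^\infty}$ small. Then $\Wass(f\lambda,\lambda)\le2\sup_\Sigma\int_\Sigma(f-1)\,d\lambda/P(\Sigma)$, where $P$ is the relative perimeter.
\item[(Q5)] Talagrand's convex distance inequality \cite[Section 4.1]{Tal} has the following consequence. Let the $X_i$ be independent and $F=\inf_\Sigma(c_\Sigma-\sum_i\chi_\Sigma(X_i))$ with $|\chi_\Sigma|\le1$. Suppose that for each $\Sigma$, at most $m$ of the functions $\chi_\Sigma(X_i)$ are non-constant. Then $F$ is within $u$ of its median except with probability $4\exp(-u^2/(16m))$.
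\item[(Q6)] Kneser's inequality \cite{Kn,St}. For a compact set $K\subset\R^2$, the function $s^{-1}\partial_s\lambda(K^s)$ is non-increasing in $s>0$.
\end{enumerate}

\medskip

{\sc Proof of Lemma~\ref{L:reg}.} Let $\Sigma'$ be a competitor, and let $B$ be a ball of radius $\le l^{4/3}$ which contains the $R'$-neighborhood of $\Sigma\triangle\Sigma'$. Write $\Sigma'^{-\varrho}$ for the set of points whose closed $\varrho$-ball lies in $\Sigma'$. The local plan of Lemma~\ref{L:sample}(i) gives
\begin{align*}
\mu(\Sigma)-\mu(\Sigma')\le\lambda(\Sigma^\varrho\cap B)-\lambda(\Sigma'^{-\varrho}\cap B).
\end{align*}
So the minimality of $\Sigma$ implies
\begin{align}\label{qm}
R\,\mathfrak{m}(B)\le\lambda\big((\Sigma'^{R'}\setminus\Sigma'^{-\varrho})\cap B\big).
\end{align}
Taking $\Sigma'=\Sigma\setminus B_s(x)$ gives $\mathfrak{m}(B_s(x))\lesssim s$.

Since $\Sigma$ is maximal, each of its boundary points is touched by an exterior ball of radius $R'$. Hence
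\begin{align}\label{mass}
\mathfrak{m}(B_R(x'))\gtrsim R\quad\mbox{for all }x'\in\partial\Sigma.
\end{align}
Every annulus of width $10R$ around $x$ within $B_{l^{5/4}}(x)$ meets $\partial\Sigma$. Otherwise $1_\Sigma$ would be constant on it, and extending this constant to the inside would make the r.~h.~s.~of \eqref{qm} vanish. Summing \eqref{mass} over annuli gives $\mathfrak{m}(B_s(x))\gtrsim s$.

\medskip

We now rescale by $s\ge\rho\gg R$. By \eqref{mass} and the upper bound, $\partial\Sigma$ meets only $O(ks/R)$ squares of a grid of mesh $R$ in $B_{ks}(x)$. So the rescaled sets $\Sigma^r$ with $0\le r\le R'$ are all asymptotically equal in $L^1_{loc}$. By the coarea formula, $\mathfrak{m}$ is, up to a factor $1+o(1)$, the average of the perimeter measures of $\Sigma^r$ over $r\in(\varrho,R')$. Compactness and lower semicontinuity of the perimeter give a subsequential limit set $E$, whose perimeter measure is at most the limit of the rescaled $\mathfrak{m}$.

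For the opposite inequality, let $E'$ be a polygonal set which is close to $E$ in $L^1$ on an annulus. In \eqref{qm}, use the set which equals the dilation of $E'$ inside a circle in this annulus and $\Sigma$ outside. Away from the circle, the r.~h.~s.~is at most $(1+o(1))Rs$ times the perimeter of $E'$ inside it. Near the circle, it is at most $CR^2$ times the number of grid squares within distance $CR$ of the circle which meet one of the two boundaries or lie in the symmetric difference. We average over the radius of the circle. The first kind of squares then contributes $O(R^2)=o(Rs)$. The second kind contributes $O(Rs)$ times the $L^1$-distance between $E$ and $E'$ on the annulus, which can be made arbitrarily small.

Approximating compactly supported perturbations of $E$ by polygonal sets, we conclude that $E$ minimizes the perimeter locally in $\R^2$ and that the rescaled $\mathfrak{m}$ converges to its perimeter measure. By the lower bound on $\mathfrak{m}$, the set $E$ is non-trivial and the boundaries converge locally in Hausdorff distance. A non-trivial perimeter minimizer in the plane is a half-plane \cite[Chapter 28]{Mag}. \qed

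\end{document}
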